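# Affine-regular hexagons and cyclically ordered rectangles in rectifiable Jordan curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vrećica and Živaljević proved that every $C^1$ Jordan curve contains six points forming a possibly flat affine-regular hexagon. We prove this for all rectifiable Jordan curves, and more generally for all Liouville regular curves, which include quasicircles. For the boundary of any star-shaped Jordan domain the hexagon is not flat. The same argument shows that these curves inscribe rectangles of every aspect ratio with the vertices in cyclic order. The proof uses finite-dimensional Morse theory on a space of matrices, where eigenvalue interlacing controls the order of the vertices.

## 1. Introduction

An affine-regular hexagon has vertices
$$m\pm u_1,\quad m\pm u_2,\quad m\pm u_3,\qquad u_1+u_2+u_3=0, \tag{$*$}$$
where the $u_j$ span the plane. Six *distinct* collinear points of the form $(*)$ will be called a *flat* hexagon. A flat hexagon is a limit of affine-regular ones.

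### Previous results

Grünbaum [Gr, p. 85] conjectured that every Jordan curve contains the vertices of an affine-regular hexagon. The convex case is classical [Be]. Vrećica and Živaljević [VŽ] proved that every $C^1$ Jordan curve contains an affine-regular or a flat hexagon. I know of no later improvement, and Greene and Lobb [GL4] list the conjecture as unsolved.

More is known for rectangles. Greene and Lobb [GL1] inscribed rectangles of every aspect ratio in smooth curves, and in [GL2] they treated some rectifiable curves. Asano and Ike [AI1], and independently Guillermou (see [AI2]), extended the result to *Liouville regular* curves. These are the Jordan curves that are uniform limits of smooth embeddings along which the primitives of $y\,dx$ converge locally uniformly. Rectifiable curves and locally monotone curves are Liouville regular [AI1]. So are curves of finite $p$-variation with $p<2$ [AI2, LP], and boundaries of Hölder domains, including quasicircles [AI2]. These rectangle theorems make no assertion about the order of the vertices along the curve.

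### New results

All Jordan curves $\gamma:\mathbb R/\mathbb Z\to\mathbb C$ are positively oriented. Put $\lambda=\frac12(x\,dy-y\,dx)$ and
$$\sigma(\gamma)=\inf_{(\gamma_k)}\ \lim_{\eta\downarrow0}\ \limsup_{k\to\infty}\ \sup_{0\le t'-t\le\eta}\Big|\int_t^{t'}\gamma_k^*\lambda\Big|,$$
where the infimum is over sequences of smooth embeddings converging uniformly to $\gamma$. A uniformly convergent sequence of primitives is equicontinuous, and $\lambda+y\,dx$ is exact. Hence $\sigma(\gamma)=0$ for every Liouville regular curve.

**Theorem 1.** *Suppose a Jordan curve $\gamma$ encloses an ellipse of area greater than $6\sigma(\gamma)$. This holds for every Liouville regular curve, and in particular for every rectifiable curve. Then $\gamma$ contains six distinct points of the form $(*)$, and the triples $\{m+u_j\}$ and $\{m-u_j\}$ alternate along $\gamma$.*

**Corollary 2.** *Every Jordan curve whose interior is star-shaped contains the vertices of a non-flat affine-regular hexagon. No regularity is assumed.*

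**Theorem 3.** *Let $0<\theta<\pi$. Suppose a Jordan curve $\gamma$ encloses a disk of radius $\rho$ with $\min(\theta,\pi-\theta)\rho^2>2\sigma(\gamma)$. This again holds for every Liouville regular curve. Then there are four distinct points in cyclic order on $\gamma$ that are the consecutive vertices of a rectangle whose diagonals meet at angle $\theta$.*

Theorem 1 extends the hexagon theorem of [VŽ] from $C^1$ curves to the whole Asano–Ike class. Theorem 3 adds the cyclic order to [GL1] and [AI1]. For general $\theta$ this appears to be new even for smooth curves.

I do not prove Grünbaum's conjecture in full. Curves with large $\sigma$ are not covered, and Theorem 1 allows flat hexagons, as [VŽ] does.

### The estimate behind both theorems

We treat two cases together:

- **(H)** $n=3$, $\theta=\pi$, $a_0=1/2$;
- **(R)** $n=2$, $0<\theta<\pi$, $a_0=\theta/\pi$.

For a multiset $X$ of $n$ complex numbers with mean $m$, let
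$$RX=\{m+e^{i\theta}(x-m):x\in X\}.$$
A *peg* in $\gamma$ is a sequence $x_1,\dots,x_{2n}$ of distinct points, in positive cyclic order on $\gamma$, such that
$$\{x_2,x_4,\dots,x_{2n}\}=R\{x_1,x_3,\dots,x_{2n-1}\}.$$
Theorems 1 and 3 assert that pegs exist. The *odd arcs* of a peg run from $x_{2j-1}$ to $x_{2j}$. If $\gamma$ is smooth, the *action* $S$ of the peg is the integral of $\lambda$ over its odd arcs. It is translation invariant, because $\sum_j(x_{2j}-x_{2j-1})=0$.

**Theorem 4.** *Let $\gamma$ be a smooth Jordan curve whose interior has area $A_1$ and contains a closed disk of area $A_0>0$. Then $\gamma$ has a peg with*
$$S\ge a_0A_0\qquad\text{and}\qquad A_1-S\ge(1-a_0)A_0 .$$

The circle shows that both constants are sharp.

The use of area integrals in peg problems goes back to Karasev and Tao [Ta]. Using spectral invariants to keep pegs from shrinking is due to Greene and Lobb [GL2]. In [GL3] they prove a monotonicity inequality of the type in Theorem 4 for nested families of curves, assuming that all inscribed $\theta$-rectangles are "elegant". We also use Chaperon's broken trajectories [Ch] and minimax values as in Viterbo [Vi]. Lifting a particle system to matrices is familiar from [KKS].

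The new step is to represent the odd and even vertices by the spectra of a normal matrix and of a rank-one perturbation of it. This forces the vertices to alternate, and it gives monotonicity with no assumption on the curve.

Sections 2–7 prove Theorem 4. Section 8 deduces the other results.

## 2. Pegs and interlacing

The *matching distance* between two $n$-element multisets is the minimum, over bijections, of the largest displacement.

**Lemma 5.** *There is a constant $C=C(\theta)$ with the following property. If some point of $X$ is within $\eta$ of some point of $RX$, then the matching distance between $X$ and $RX$ is at most $C\eta$. In particular, $X$ and $RX$ are disjoint or equal.*

*Proof.* Assume $m=0$. In case (R), $X=\{\pm u\}$ and $|u|\min|1\pm e^{i\theta}|\le\eta$, which suffices.

In case (H), $X=\{u_1,u_2,u_3\}$ has sum zero and $RX=-X$. An inequality $|u_i+u_j|\le\eta$, with $i=j$ allowed, gives $|u_k|\le\eta$ for some $k$, say $k=3$. Match $u_1,u_2,u_3$ with $-u_2,-u_1,-u_3$. ∎

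Let $C_b$ denote the circle centred at $0$ that encloses area $b$.

**Lemma 6.** *For a peg in $C_b$, the odd vertices form a regular $n$-gon centred at $0$ (an antipodal pair if $n=2$). The odd arcs have total angle $2\pi a_0$, and $S=a_0b$.*

*Proof.* The $2n\ge4$ vertices are symmetric about $m$, so they lie both on $C_b$ and on its reflection in $m$. Hence $m=0$. Two or three vectors of equal length with sum zero form a regular polygon. Each odd arc therefore has angle $\theta$ in case (R), and $\pi/3$ in case (H). ∎

For $0<a<1$ and a unit vector $v\in\mathbb C^n$, define the unitary matrix
$$U=U(a,v)=I+(e^{2\pi ia}-1)vv^*,\qquad \det U=e^{2\pi ia}\ne1 .$$
If $Z=\operatorname{diag}(z_j)$, the rank-one determinant formula gives
$$\frac{\det(w-ZU)}{\det(w-Z)}=1-(e^{2\pi ia}-1)\sum_j\frac{|v_j|^2z_j}{w-z_j}. \tag{1}$$
Spectra are always counted with multiplicity.

**Lemma 7.** *Let $Z$ be normal, with $Z^*Zv=r^2v$ and $r>0$. Suppose that $\varphi(\operatorname{spec}ZU)=R\,\varphi(\operatorname{spec}Z)$ for an injective map $\varphi:\mathbb C\to\mathbb C$. Then the eigenvalues of $Z$ and $ZU$ are $2n$ distinct points that alternate on the circle $|z|=r$. The positive arcs from each eigenvalue of $Z$ to the next eigenvalue of $ZU$ have total angle $2\pi a$.*

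*Proof.* The space $E=\ker(Z^*Z-r^2)$ contains $v$. Both $Z$ and $ZU$ preserve $E$ and $E^\perp$. They agree on $E^\perp$ and have different determinants on $E$. So their spectra differ, and by Lemma 5 they are disjoint. Thus $E^\perp=0$, and $Z/r$ and $ZU/r$ are unitary.

Diagonalize $Z$ unitarily. The left side of (1) has no cancellation, so the $z_j$ are distinct and all $v_j\neq0$. Write $z_j=re^{i\beta_j}$. By (1), $re^{i\beta}$ is an eigenvalue of $ZU$ exactly when
$$\sum_j|v_j|^2\cot\frac{\beta-\beta_j}{2}=\cot\pi a .$$
Between consecutive $\beta_j$ the left side decreases from $+\infty$ to $-\infty$, so the spectra alternate. The total angle in question lies in $(0,2\pi)$. It is congruent to $2\pi a$ modulo $2\pi$, because $\det U=e^{2\pi ia}$. ∎

## 3. The variational problem

Let $\gamma$ be as in Theorem 4. Translate it so that the given disk $\Delta$ is bounded by $C_{A_0}$. Hamiltonian flows follow the convention $\dot z=i\nabla K_t(z)$.

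### 3.1. A planar Hamiltonian

There is a smooth Hamiltonian $K_t$, $0\le t\le1$, supported in a compact subset of $\mathbb C\setminus\Delta$, whose time-one map takes $C_{A_1}$ to $\gamma$.

To see this, join these two essential simple closed curves by a smooth isotopy in the annulus $\mathbb C\setminus\Delta$. The radial diffeomorphism of this annulus that multiplies $\pi|z|^2-A_0$ by a positive constant multiplies areas by that constant. Using such maps, arrange that every curve of the isotopy encloses area $A_1$. The contraction of the area form with the velocity of the isotopy is then exact on each curve. Extending its primitives, with the appropriate sign, to small tubular neighbourhoods gives $K_t$.

For $s\in[0,1]$, let $\varphi_s$ be the time-one map of $sK_t$. Then $\varphi_0=\mathrm{id}$ and $\varphi_1(C_{A_1})=\gamma$. Every $\varphi_s$ is the identity on $\Delta$, and also on and outside $C_B$, for some fixed $B>A_1$.

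Choose $L$ so that $|\int\varphi_s^*\lambda|\le La$ over any union of arcs of total angle $2\pi a$ in $C_b$, for all $s$ and all $b\le B$. Fix $\delta>0$ with
$$2\delta<\min(a_0,1-a_0),\qquad 2L\delta<\min(a_0,1-a_0)A_0. \tag{2}$$
Fix a smooth function $\alpha:\mathbb R\to[\delta,1-\delta]$ such that $\alpha(\tau)=\tau$ on $[2\delta,1-2\delta]$, $0\le\alpha'\le1$, and $\alpha'$ has compact support.

### 3.2. Lifting to matrices

Let $V=M_n(\mathbb C)$, with inner product $\langle Z,W\rangle=\operatorname{Re}\operatorname{tr}Z^*W$. Write $Z=P+iQ$ with $P,Q$ Hermitian. Hamilton's equation is $\dot Z=i\nabla H$, and the action of a path is $\int\langle P,dQ\rangle-H\,dt$.

We lift $K_t$ by the Weyl calculus. Write $K_t(x+iy)=\iint k_t(\mu,\nu)e^{i(\mu x+\nu y)}\,d\mu\,d\nu$, with $k_t$ a Schwartz function, and set
$$\widehat K_t(P+iQ)=\iint k_t(\mu,\nu)\operatorname{tr}e^{i(\mu P+\nu Q)}\,d\mu\,d\nu .$$
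This function is real and invariant under unitary conjugation. By Duhamel's formula, each derivative of $Y\mapsto e^{iY}$ is bounded on Hermitian matrices. Hence $\widehat K_t$ and each of its derivatives are bounded on $V$. Since $d\operatorname{tr}e^{iY}=i\operatorname{tr}(e^{iY}dY)$, we have
$$\widehat K_t(\operatorname{diag}z_j)=\sum_jK_t(z_j),\qquad \nabla\widehat K_t(\operatorname{diag}z_j)=\operatorname{diag}\nabla K_t(z_j).$$

Let $\Phi_s$ be the time-one map of $s\widehat K_t$. It is bi-Lipschitz and commutes with unitary conjugation. On a normal matrix it keeps the eigenvectors and applies $\varphi_s$ to the eigenvalues.

For $Z\in V$, put $m=\frac1n\operatorname{tr}Z$ and $RZ=mI+e^{i\theta}(Z-mI)$. Given $a,v,s$, consider the following Hamiltonian for $0\le t\le4$.

| time | $H_t(Z)$ | map generated |
|---|---|---|
| $[0,1]$ | $\pi a\lvert Zv\rvert^2$ | $Z\mapsto ZU(a,v)$ |
| $[1,2]$ | $s\widehat K_{t-1}(Z)$ | $\Phi_s$ |
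| $[2,3]$ | $-\frac\theta2\lvert Z-mI\rvert^2$ | $R^{-1}$ |
| $[3,4]$ | $-s\widehat K_{4-t}(Z)$ | $\Phi_s^{-1}$ |

In the first stage the trajectory from $Z$ is $Z\exp(2\pi iat\,vv^*)$.

### 3.3. Broken trajectories

The Hessians of $H_t$ are bounded uniformly in $Z,t,a,v,s$. Choose a multiple $N$ of $4$ so large that, with $t_j=4j/N$, the flow over each interval $[t_{j-1},t_j]$ has differential within $1/2$ of the identity. By the contraction principle, there is exactly one trajectory on such an interval with prescribed initial $P$ and final $Q$. It depends smoothly on these data and on the parameters.

Let
$$M=\mathbb R\times S^{2n-1}\times \mathrm U(n)\times V^N,$$
with points $p=(\tau,v,g,\mathbf Z)$, where $\mathbf Z=(Z_0,\dots,Z_{N-1})$. Put
$$a=\alpha(\tau),\qquad Z_N=gZ_0g^{-1},\qquad Z_j=P_j+iQ_j .$$
Let $\zeta_j$ be the trajectory on $[t_{j-1},t_j]$ determined by $P_{j-1}$ and $Q_j$. Denote its endpoints by $P_{j-1}+i\widetilde Q_{j-1}$ and $\widetilde P_j+iQ_j$. For $A\in[A_0,A_1]$ define
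$$G_s=\sum_{j=1}^N\Big(\int_{\zeta_j}\big(\langle P,dQ\rangle-H\,dt\big)+\langle P_{j-1},\widetilde Q_{j-1}-Q_{j-1}\rangle\Big),$$
$$F_{s,A}=G_s+A\,\alpha(\tau)+\tau-\alpha(\tau).$$

Write $\xi=dg\,g^{-1}$. The first variation formula gives
$$dG=\sum_{j=1}^N\Big(\langle\widetilde Q_{j-1}-Q_{j-1},dP_{j-1}\rangle+\langle\widetilde P_j-P_j,dQ_j\rangle-\int_{\zeta_j}d_{a,v,s}H\,dt\Big)+\langle P_N,[\xi,Q_N]\rangle. \tag{3}$$
In particular, everywhere on $M$,
$$|\partial_sF_{s,A}|\le2\sup|\widehat K|,\qquad 0<\partial_AF_{s,A}<1. \tag{4}$$

Give $M$ the product of the standard metrics on the first three factors and the Cerami metric $|d\mathbf Z|^2/(1+|\mathbf Z|^2)$ on $V^N$. This metric is complete.

## 4. Critical points

In Sections 4 and 5 we fix $s$ and $A$ and drop them from the notation.

**Lemma 8.** *Let $p\in M$ and $\varepsilon=\|dF(p)\|\le1$. Put $Z=Z_0$ and $r=|Zv|$, and let $Z(t)$ be the unbroken trajectory starting at $Z$. Then, with constants independent of $p$,*
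$$\begin{aligned}
&\text{(a)}\quad Z_j-Z(t_j)=O(\varepsilon)\quad(0\le j<N),\\
&\text{(b)}\quad \Phi(ZU)-R\Phi(gZg^{-1})=O(\varepsilon),\\
&\text{(c)}\quad [Z,Z^*]=O(\varepsilon),\\
&\text{(d)}\quad Z^*Zv-r^2v=O(\varepsilon),\\
&\text{(e)}\quad (\pi r^2-A)\alpha'(\tau)-(1-\alpha'(\tau))=O(\varepsilon).
\end{aligned}$$
*Conversely, if all the left sides vanish, then $p$ is critical.*

*Proof.* By (3), the jumps $\widetilde Q_{j-1}-Q_{j-1}$ and $\widetilde P_j-P_j$ are the components of the Euclidean gradient in $\mathbf Z$. They are therefore $O(\varepsilon')$, where $\varepsilon'=\varepsilon/(1+|\mathbf Z|)$. The flows are uniformly Lipschitz, so all the $\zeta_j$ and all the $Z_j$, including $Z_N$, are within $O(\varepsilon')$ of the unbroken trajectory. This gives (a) and (b).

All these trajectories have size $O(1+|\mathbf Z|)$. Removing the jumps thus changes any quadratic expression in them by $O(\varepsilon)$.

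The derivative in $g$ now gives $[P_N,Q_N]=O(\varepsilon)$, which is (c). Since $|Z(t)v|=r$ for $0\le t\le 1$, the derivative in $\tau$ gives (e).

Finally, $y=Z^*Zv-r^2v$ satisfies $v^*y=0$, and for $0\le t\le1$,
$$Z(t)^*Z(t)v=r^2v+e^{2\pi iat}y .$$
Up to $O(\varepsilon)$, the gradient in $v$ on the sphere is therefore $-2\pi a\int_0^1e^{2\pi iat}y\,dt$. This vector has norm $2\sin(\pi a)|y|\ge2\sin(\pi\delta)|y|$, which gives (d).

The same formulas prove the converse. ∎

**Lemma 9.** *Every critical value of $F$ in $(2L\delta,\,A-2L\delta)$ is the action of a peg in $\varphi(C_A)$.*

*Proof.* Let $p$ be critical and put $b=\pi r^2$. By (e), $\alpha'(\tau)>0$ and $b\ge A$. By (b) and (c), $Z$ and $ZU$ are normal and $\varphi(\operatorname{spec}ZU)=R\varphi(\operatorname{spec}Z)$. By (d), Lemma 7 applies. So the eigenvalues $z_j$ of $Z$ and $w_j$ of $ZU$ can be labelled to occur on $C_b$ in the order $z_1,w_1,\dots,z_n,w_n$. Their images under $\varphi$ form a peg in $\varphi(C_b)$. Let $S$ be its action.

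At $p$, the value of $G$ is the action of the unbroken trajectory. Its endpoints are unitarily conjugate, so $\langle P,Q\rangle$ takes the same value at both. We may therefore replace $\langle P,dQ\rangle$ by $\frac12(\langle P,dQ\rangle-\langle Q,dP\rangle)$. With this form the first and third stages contribute zero, since their Hamiltonians are homogeneous quadratics.

Let $f(z)=\int(\lambda-sK_t\,dt)$ along the planar trajectory from $z$. Then $df=\varphi^*\lambda-\lambda$. The second stage contributes $\sum f(w_j)$ and the fourth contributes $-\sum f(z_j)$. Integrating $df$ over the arcs from $z_j$ to $w_j$, which have total angle $2\pi a$, gives $G=S-ab$. Hence
$$F(p)=S-(b-A)a+\tau-a. \tag{5}$$

If $\tau\in[2\delta,1-2\delta]$, then $a=\tau$ and (e) gives $b=A$. So $F(p)=S$, as required.

Otherwise $a\ne a_0$, so $b<B$ by Lemma 6. If $\tau<2\delta$, then $\tau\le a\le2\delta$, and (5) gives $F(p)\le S\le2L\delta$.

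If $\tau>1-2\delta$, then $\tau\ge a\ge1-2\delta$. The integral of $\lambda$ over the remaining arcs of the peg is $b-S$, so $b-S\le2L\delta$. Then (5) gives
$$F(p)\ge A-(b-S)+(b-A)(1-a)\ge A-2L\delta .\qquad∎$$

## 5. Compactness

**Lemma 10.** *Every sequence in $M$ along which $\|dF\|\to0$ has a convergent subsequence.*

*Proof.* We omit the sequence index. By (e), $\tau$ eventually lies in the compact support of $\alpha'$, and $\liminf\pi r^2\ge A>0$. By (a), it suffices to bound $Z$ along a subsequence. Conditions (b)–(e) are invariant under a unitary change of basis.

*Step 1: $Z$ is almost diagonal.* Choose an orthonormal basis in which $Z$ is upper triangular. Then
$$\sum_kk\,(Z^*Z-ZZ^*)_{kk}=\sum_{j<k}(k-j)|Z_{jk}|^2 .$$
So (c) gives $Z=D+o(1)$, with $D=\operatorname{diag}(d_j)$. By (b),
$$ZU=gD'g^{-1}+o(1),$$
where $D'=\Phi^{-1}R\Phi(D)$ is diagonal and $\varphi(\operatorname{spec}D')=R\varphi(\operatorname{spec}D)$.

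*Step 2: splitting the spectrum.* Put $u=Zv/r$, a unit vector. By (d),
$$Dv=ru+o(1),\qquad D^*u=rv+o(1).$$
Taking absolute values of the $j$th coordinates and adding gives $(|d_j|-r)(|u_j|+|v_j|)\to0$. In particular,
$$(|d_j|-r)v_j\to0. \tag{6}$$

Pass to a subsequence on which $a\to a_\infty$, $v\to v_\infty$, and each $d_j/r$ has a limit $\omega_j$ in the Riemann sphere. Let $J=\{j:|\omega_j|=1\}$.

For $j\notin J$, the quantity $\big||d_j|-r\big|$ is eventually at least a fixed positive multiple of $\max(r,|d_j|)$. So (6) gives $v_j\to0$ and $d_jv_j\to0$. Thus $v_\infty\in\mathbb C^J$.

Let $T=\operatorname{diag}(\omega_j)_{j\in J}$ and $D''=\operatorname{diag}(d_j)_{j\notin J}$. Let $U_\infty$ be the restriction of $U(a_\infty,v_\infty)$ to $\mathbb C^J$. Since $Dv/r\to Tv_\infty$, we have
$$D/r=T\oplus(D''/r)+o(1),\qquad gD'g^{-1}/r=TU_\infty\oplus(D''/r)+o(1).$$
Apart from the error terms, all these matrices are normal. By the Hoffman–Wielandt theorem [HW], the matching distance between the spectra of two normal matrices is at most the Frobenius norm of their difference. So the corresponding spectra match up to $o(1)$.

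*Step 3: $J=\{1,\dots,n\}$.* Suppose not. Then $D$ and $D'$ have eigenvalues at distance $o(r)$ from each other. Since $\varphi$ is bi-Lipschitz, Lemma 5 shows that their entire spectra match up to $o(r)$. Divide by $r$, pass to the limit in the Riemann sphere, and cancel the common points $\omega_j$, $j\notin J$. This gives $\operatorname{spec}T=\operatorname{spec}TU_\infty$, contradicting $\det U_\infty\ne1$. Hence $|Z|=O(r)$.

*Step 4: $r$ is bounded.* Suppose $r\to\infty$ along a subsequence. Then $\varphi$ eventually fixes all eigenvalues of $D$ and $D'$, so $\operatorname{spec}TU_\infty=R\operatorname{spec}T$. Lemmas 7 and 6 give $a_\infty=a_0$. By (2), $\alpha'(\tau)=1$ eventually. Now (e) gives $\pi r^2\to A$, a contradiction. ∎

## 6. The round case

**Lemma 11.** *The critical set $\mathcal C$ of $F_{0,A_0}$ is a nonempty compact manifold at level $a_0A_0$. It is nondegenerate in the sense of Morse–Bott.*

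*Proof.* Here $\Phi=\mathrm{id}$. By Lemma 6 and the proof of Lemma 9, every critical point has $\tau=a=a_0$, $\pi r^2=A_0$ and value $a_0A_0$. Moreover, $Z$ is normal with characteristic polynomial $w^n-\kappa$, where $|\kappa|=r^n$.

For such a $Z$, the matrix $RZ=e^{i\theta}Z$ has characteristic polynomial $w^n-e^{2\pi ia_0}\kappa$. We also have
$$\frac{\kappa}{w^n-\kappa}=\frac1n\sum_j\frac{z_j}{w-z_j}.$$
So by (1), $ZU$ is unitarily conjugate to $RZ$ exactly when $|v_j|^2=1/n$ for all $j$, in an orthonormal eigenbasis of $Z$.

Lemma 8 now describes $\mathcal C$ completely. The matrix $Z$ ranges over one orbit of unitary conjugations and scalar rotations. Given $Z$, the vector $v$ ranges over an $n$-torus. Given both, $g$ ranges over a coset of the centralizer of $Z$, another $n$-torus. The remaining $Z_j$ are determined by (a). Thus $\mathcal C$ is a nonempty compact submanifold.

Let $\dot p$ be in the kernel of the Hessian at $p\in\mathcal C$. Along a curve with velocity $\dot p$, the differential $dF$ vanishes to second order. By Lemma 8, the left sides of (a)–(e) have zero derivative in the direction $\dot p$. So $\dot p$ is determined by $(\dot\tau,\dot v,\dot g,\dot Z)$, and $\dot r=0$ by (e). We show that $\dot p$ is tangent to $\mathcal C$ by subtracting tangent vectors to $\mathcal C$ from it. Work in a basis where $Z=\operatorname{diag}(z_j)$.

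For $j\ne k$ write $\dot Z_{jk}=\chi_{jk}(z_k-z_j)$, and put $\chi_{jj}=0$. The linearization of (c) says that $\chi_{jk}+\overline{\chi_{kj}}=0$. So the off-diagonal part of $\dot Z$ is $[\chi,Z]$ with $\chi$ skew-Hermitian. After subtracting an infinitesimal unitary change of basis, we may assume that $\dot Z$ is diagonal.

Since $Z^*Z=r^2I$ and all $v_j\ne0$, the linearization of (d) gives $\dot z_j=ic_jz_j$ with $c_j$ real. Thus $Z^*Z$ is stationary. So is $(ZU)^*(ZU)$, and hence, by (b), so is $(RZ)^*(RZ)$. With $\dot m=\frac1n\sum ic_jz_j$, this says
$$\operatorname{Re}\big(\bar z_j(e^{-i\theta}-1)\dot m\big)=0\quad\text{for all }j.$$
In case (H) the $z_j$ span the plane, so $\dot m=0$ and $c_1=c_2=c_3$. In case (R) the condition reads $(c_1-c_2)\sin\theta=0$, so $c_1=c_2$. After subtracting an infinitesimal scalar rotation, we may assume that $\dot Z=0$.

By (b), the characteristic polynomial of $ZU$ is now stationary. By (1), each $(e^{2\pi ia}-1)|v_j|^2$ is stationary. Summing over $j$ gives $\dot\tau=\dot a=0$, and then each $|v_j|$ is stationary. Subtracting an infinitesimal diagonal unitary change of basis makes $\dot v=0$ and keeps $\dot Z=0$.

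Finally, (b) shows that $g^{-1}\dot g$ commutes with $Z$. The remaining vector is therefore tangent to $\mathcal C$. ∎

## 7. Proof of Theorem 4

Put $F_0=F_{0,A_0}$ and $c_0=a_0A_0$. By (4), there is a constant $d>0$ with $|F_{s,A}-F_0|\le d$ on $M$ for all $s$ and $A$. Let
$$M^-=\{F_0\le c_0-3d\}.$$
We use singular homology with $\mathbb Z/2$ coefficients.

The metric on $M$ is complete, and by Lemma 10 every $F_{s,A}$ satisfies the Palais–Smale condition. So the usual deformation lemma holds for each of them.

By Lemma 11, $c_0$ is the only critical value of $F_0$. Crossing it attaches the negative disk bundle of $\mathcal C$ to the sublevel set [Bo]. The Thom isomorphism gives $H_*(M,M^-)\ne0$. Every class in this group has a representative in $\{F_0\le c\}$ if $c>c_0$, and no nonzero class has one if $c<c_0$.

Fix a nonzero class and define
$$c(s,A)=\inf_\Sigma\ \max_{\operatorname{supp}\Sigma}F_{s,A},$$
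where $\Sigma$ runs over the relative cycles representing it. Then $c(0,A_0)=c_0$, and
$$c(s,A)\ge c_0-d>\sup_{M^-}F_{s,A}.$$
By the deformation lemma, $c(s,A)$ is a critical value of $F_{s,A}$. By (4), it is continuous in $s$, and
$$c(s,A_0)\le c(s,A_1)\le c(s,A_0)+A_1-A_0. \tag{7}$$

Every $\varphi_s$ fixes $C_{A_0}$. By Lemmas 9 and 6, the only possible critical value of $F_{s,A_0}$ in $(2L\delta,A_0-2L\delta)$ is $c_0$. By (2), $c_0$ lies in this interval. Continuity in $s$ therefore gives $c(1,A_0)=c_0$. Now (7) gives
$$a_0A_0\le c(1,A_1)\le A_1-(1-a_0)A_0 .$$
By (2) and Lemma 9, $c(1,A_1)$ is the action of a peg in $\varphi_1(C_{A_1})=\gamma$. ∎

## 8. Non-smooth curves

### Proof of Theorems 1 and 3

Affine maps of determinant one change $\lambda$ by an exact form, so they preserve $\sigma$. They also preserve configurations of the form $(*)$. In case (H) we may therefore assume that the ellipse is a disk.

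In both cases, after shrinking the disk slightly, the interior of $\gamma$ contains a closed disk $\Delta$ of area $A_0$ with
$$n\,\sigma(\gamma)<\min(a_0,1-a_0)A_0 .$$
So there are smooth embeddings $\gamma_k\to\gamma$ and a number $\eta>0$ such that, for all large $k$,
$$n\Big|\int_t^{t'}\gamma_k^*\lambda\Big|<\min(a_0,1-a_0)A_0\qquad\text{whenever }0\le t'-t\le\eta. \tag{8}$$

For large $k$, the curve $\gamma_k$ has winding number one about every point of $\Delta$. Theorem 4 gives a peg in $\gamma_k$, with parameters
$$t_1^k<\dots<t_{2n}^k<t_{2n+1}^k=t_1^k+1,\qquad t^k_1\in[0,1].$$
The integral of $\gamma_k^*\lambda$ is at least $a_0A_0$ over the $n$ odd intervals $[t^k_{2j-1},t^k_{2j}]$. It is at least $(1-a_0)A_0$ over the $n$ even intervals.

Pass to a subsequence with $t_j^k\to t_j$. By (8), at least one odd and at least one even limiting interval have positive length.

The multiset $X=\{\gamma(t_{2j-1})\}$ satisfies $RX=\{\gamma(t_{2j})\}$. Suppose that $t_j=t_{j+1}$ for some $j$. Then $X$ meets $RX$, so $X=RX$ by Lemma 5. Since $\gamma$ is injective, the multisets $\{t_{2j-1}\}$ and $\{t_{2j}\}$ agree in $\mathbb R/\mathbb Z$.

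The indicator function of the union of the odd intervals then has zero distributional derivative on $\mathbb R/\mathbb Z$, so it is constant almost everywhere. This is impossible, because both an odd and an even interval have positive length.

Hence $t_1<\dots<t_{2n}<t_1+1$, and the points $\gamma(t_j)$ form a peg in $\gamma$. ∎

### Proof of Corollary 2

Let the interior $\Omega$ be star-shaped about $0\in\Omega$. Let $h$ be a Riemann map from the unit disk onto $\Omega$ with $h(0)=0$. By Carathéodory's theorem, the smooth curves $\gamma_\rho(t)=h(\rho e^{2\pi it})$ converge uniformly, as $\rho\uparrow1$, to a parametrization $\gamma$ of $\partial\Omega$.

The classical criterion for starlike maps gives $\operatorname{Re}(zh'/h)>0$. So the arguments $\vartheta_\rho$ of $\gamma_\rho$ are increasing. Suitably normalized, they converge uniformly to a continuous argument of $\gamma$. Since $\gamma_\rho^*\lambda=\frac12|\gamma_\rho|^2\,d\vartheta_\rho$, it follows that $\sigma(\gamma)=0$. The argument of $\gamma$ is nondecreasing with total increase $2\pi$, so each ray from $0$ meets $\gamma$ in a point or a segment.

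Theorem 1 gives six distinct points $m\pm u_j$ whose signs alternate along $\gamma$. Suppose they lie on a line $\ell$. In a suitable coordinate on $\ell$, the $u_j$ are $p,q,-p-q$ with $0<p<q$. The signs therefore occur along $\ell$ in the order
$$+\ -\ -\ +\ +\ -\,.$$

If $0\notin\ell$, the order along $\ell$ is the order by argument, up to reversal. This is also the cyclic order along $\gamma$, which contradicts alternation.

If $0\in\ell$, then $\gamma\cap\ell$ consists of two segments, possibly degenerate. One of the adjacent pairs $(-,-)$ and $(+,+)$ lies in a single segment. That pair is joined by a subarc of $\gamma$ containing no other vertex, which again contradicts alternation.

So the hexagon is not flat. ∎

## References

- [AI1] T. Asano, Y. Ike, *The rectifiable rectangular peg problem*, arXiv:2412.21057.
- [AI2] T. Asano, Y. Ike, *Liouville regular Jordan curves*, arXiv:2609.11598.
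- [Be] A. S. Besicovitch, *Measure of asymmetry of convex curves*, J. London Math. Soc. 23 (1948).
- [Bo] R. Bott, *Nondegenerate critical manifolds*, Ann. of Math. 60 (1954).
- [Ch] M. Chaperon, *Une idée du type « géodésiques brisées » pour les systèmes hamiltoniens*, C. R. Acad. Sci. Paris 298 (1984).
- [GL1] J. E. Greene, A. Lobb, *The rectangular peg problem*, Ann. of Math. 194 (2021).
- [GL2] J. E. Greene, A. Lobb, *Floer homology and square pegs*, preprint, 2024.
- [GL3] J. E. Greene, A. Lobb, *Square pegs between two graphs*, arXiv:2407.07798.
- [GL4] J. E. Greene, A. Lobb, *Polynomial inscriptions*, arXiv:2412.09546.
- [Gr] B. Grünbaum, *Arrangements and Spreads*, AMS, 1972.
- [HW] A. J. Hoffman, H. W. Wielandt, *The variation of the spectrum of a normal matrix*, Duke Math. J. 20 (1953).
- [KKS] D. Kazhdan, B. Kostant, S. Sternberg, *Hamiltonian group actions and dynamical systems of Calogero type*, Comm. Pure Appl. Math. 31 (1978).
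- [LP] X. Li, Y. Pan, *Rectangular pegs on Jordan curves of finite $p$-variation*, arXiv:2609.04918.
- [Ta] T. Tao, *An integration approach to the Toeplitz square peg problem*, Forum Math. Sigma 5 (2017).
- [Vi] C. Viterbo, *Symplectic topology as the geometry of generating functions*, Math. Ann. 292 (1992).
- [VŽ] S. T. Vrećica, R. T. Živaljević, *Fulton–MacPherson compactification, cyclohedra, and the polygonal pegs problem*, arXiv:0810.1439.
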